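\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}[1]{\vskip 0.1in\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\LARGE\bf Entire Affine K\"ahler-Ricci Flat Graphs and Calabi-Yau Manifolds of Infinite Type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:} The gradient image of an entire convex solution of $\det D^2f=e^{x_n}$ is shown to be the epigraph of a convex function $\varphi$ on $\R^{n-1}$. An epigraph arises from a solution with bounded second derivatives in $x_1,\dots,x_{n-1}$ if and only if
$$\int_{|\mu|>1}|\varphi(\mu)|\,|\mu|^{-n-1}d\mu<\infty,$$
and these solutions are then parametrized by the positive definite matrices of order $n-1$. This extends the toric Anderson-Kronheimer-LeBrun metrics, with their sharp convergence condition, to all dimensions. It gives complete manifolds of infinite topological type with holonomy $SU(n)$ for every $n\ge3$. Without the bound on second derivatives, uniqueness fails for $n=3$.

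\vskip6pt\noindent{\bf 2020 AMS Classification:} 53A15, 35J96, 53C25.

\noindent{\bf Key words:} Monge-Amp\`ere equation; K\"ahler-Ricci flat; infinite topological type.

\section*{\S1. Introduction}

By the work of J\"orgens [J], Calabi [Ca] and Pogorelov [P], quadratic polynomials are the only entire convex solutions of $\det D^2f=1$. More generally, the Hessian metric of a convex graph is K\"ahler-Ricci flat when $\log\det D^2f$ is affine. If this function is not constant, an affine change of variables gives
$$\det D^2f=e^t,\qquad x=(x',t)\in\R^m\times\R,\quad m=n-1\ge1.\leqno(1.1)$$
The Legendre transform $u$ of $f$, a function of $\xi=(\mu,y)=\nabla f$, satisfies
$$\det D^2u=e^{-u_y}.\leqno(1.2)$$
The rigidity theorem of Li and Xu [L-X] shows that (1.2) has no solution on all of $\R^n$. They also point out that (1.1) does have entire solutions. Berman [B] found homogeneous ones whose gradient image is a convex cone, and noted that the space of all solutions is infinite dimensional. We ask which convex sets are gradient images, and how many solutions each one carries. No asymptotic shape will be assumed.

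For a convex function $\varphi:\R^m\to\R$ put $P_\varphi=\{y>\varphi(\mu)\}$. A translation and a shear $y\mapsto y+b\cdot\mu$ arrange that $\varphi\ge\varphi(0)=0$. We write $A(\mu)$ for $A\mu\cdot\mu$.

\hd{Theorem 1.1.} {\it Let $f$ be an entire convex solution of (1.1). Then $\nabla f(\R^n)=P_\varphi$ for some convex $\varphi:\R^m\to\R$. If $\varphi\ge\varphi(0)=0$, the volumes of the sets $\Sigma_h=\{\varphi(\mu)\le h,\ \varphi(-\mu)\le h\}$ satisfy
$$\int_1^\infty|\Sigma_h|^{-2/m}\,dh<\infty.\leqno(1.3)$$
Moreover $M(e)=\sup_{\R^n}f_{ee}$, $e\in\R^m$, is a quadratic form on the subspace where it is finite.}

\vskip0.1in
We call the nonnegative form $A(a)=\sup_e\{2a\cdot e-M(e)\}$ the {\it form at infinity} of $f$. It is positive definite exactly when $D^2_{x'}f$ is bounded, and then $M=A^{-1}$.

\hd{Main Theorem.} {\it Let $\varphi:\R^m\to\R$ be convex and let $A$ be positive definite. Equation (1.1) has an entire convex solution with gradient image $P_\varphi$ and form at infinity $A$ if and only if
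$$\int_{|\mu|>1}\frac{|\varphi(\mu)|}{|\mu|^{n+1}}\,d\mu<\infty.\leqno(1.4)$$
The solution is unique up to a translation in $x'$ and an additive constant.}

\vskip0.1in
Condition (1.4) is equivalent to (1.3) with $|\Sigma_h|^{1/m}$ replaced by the inradius of $\Sigma_h$. So if the $\Sigma_h$ have bounded eccentricity, (1.4) decides whether $P_\varphi$ carries any solution at all.

To state the geometric form of the result, call $\varphi$ a {\it Delzant function} if it is a locally finite maximum of functions $\nu\cdot\mu-c(\nu)$ with $\nu\in\mathbb Z^m$, if $\bar P_\varphi$ has a vertex, and if the normals $(-\nu,1)$ of the facets through each vertex form a basis of $\mathbb Z^n$. There may be infinitely many vertices. Then $\bar P_\varphi$ is the image of the proper moment map of a toric Calabi-Yau manifold $X_\varphi$ of real dimension $2n$; see [K-L]. We consider torus invariant K\"ahler metrics compatible with its symplectic form, up to equivariant symplectomorphisms preserving the moment map.

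\hd{Theorem 1.2.} {\it Every such Ricci flat metric on $X_\varphi$ is complete, and $\operatorname{Vol}B(r)\ge cr^{n+1}$ for large $r$. Ricci flat metrics with $\operatorname{Vol}B(r)=O(r^{n+1})$ exist if and only if (1.4) holds. They then correspond bijectively to the positive definite matrices of order $n-1$.}

\hd{Corollary 1.3.} {\it For every $n\ge3$ there is a complete simply connected Ricci flat K\"ahler manifold of complex dimension $n$ with holonomy $SU(n)$ and infinite dimensional homology.}

\vskip0.1in
Positivity of $A$ cannot be dropped from the uniqueness statement.

\hd{Theorem 1.4.} {\it For $n=3$ there are a Delzant function $\varphi$ and two entire solutions of (1.1), both with gradient image $P_\varphi$ and with $A=0$, which do not differ by a translation and a constant.}

\hd{Remark 1.} For $n=2$ the problem is linear, by the ansatz of Gibbons and Hawking [G-H]. A solution corresponds to the sum of a constant $A\ge0$ and the Newton potential in $\R^3$ of the measure $\varphi''$. For $\varphi''=\sum\delta_{p_k}$, (1.4) is the condition $\sum(1+|p_k|)^{-1}<\infty$ of Anderson, Kronheimer and LeBrun [A-K-L]. In particular Theorem 1.4 has no analogue for $n=2$.

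\hd{Remark 2.} Hyperk\"ahler manifolds of infinite topological type in higher dimensions were obtained by Goto [Go] and by Dancer and Swann [D-S]. We know of no earlier example with holonomy $SU(n)$, $n\ge3$. On $\mathbb C^n$, metrics of Taub-NUT type with volume growth $r^{n+1}$ were constructed by Y.~Li [Li] for $n=3$ and by Ma [Ma] for $n\ge4$; Li also proved uniqueness under decay conditions. Apostolov and Cifarelli [A-C] found toric examples with growth $r^{2n-1}$. The moment polyhedron of $\mathbb C^n$ has a single vertex.

\hd{Remark 3.} We do not classify the solutions with degenerate $A$. For sets $\Sigma_h$ of unbounded eccentricity we do not decide which domains satisfying (1.3) but not (1.4) carry one.

\hd{Remark 4.} Section 3 adapts the methods of Pogorelov [P] and Cheng-Yau [C-Y]. We then pass to the generalized Gibbons-Hawking equation of Pedersen-Poon [P-P] and Zharkov [Z]. The main point is to measure the Hessian against a {\it lower bound} for it. The error is then convex in $\mu$, and the nonlinear terms can be integrated up to the boundary without loss. The iteration over scales follows Caffarelli [Caf], and the uniqueness proof is in the spirit of Sz\'ekelyhidi [Sz]. The use of translates in \S6 and \S7 goes back to Bedford and Taylor [B-T].

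\section*{\S2. Preliminaries}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$. We use two groups of standard facts.

\hd{(F1)} (Caffarelli; see [F].) Suppose the Monge-Amp\`ere density of a convex function is locally bounded between positive constants. Its contact set with a supporting plane is a point or has no extreme point in the domain. In an affinely normalized compact section there are interior estimates for the modulus of convexity and the $C^{1,\alpha}$ norm, and for the $C^{2,\alpha}$ norm if the density is H\"older continuous. Consequently entire Alexandrov solutions of (1.1) are smooth with positive Hessian, and solutions of (1.1) converging locally uniformly to a strictly convex function converge smoothly.

\hd{(F2)} If $w$ is convex on a ball $U$ and $U'$ is a smaller concentric ball, then
$$\inf_{\ell\ \rm affine}\sup_{U'}|w-\ell|\le C\int_U\Delta w,\qquad \sup_{U'}|w|\le C\int_U|w|,$$
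and the $k\times k$ minors of $D^2w$ have $L^1(U')$ norm at most $C\sup_U|w|^k$. Here $C$ depends on the radii. The last bound follows by estimating the volume of the gradient image of $w+|\mu|^2\sup_U|w|$.

\vskip0.1in
A {\it solution on} an open convex set $P$ is a smooth solution $u$ of (1.2) with $D^2u>0$ and $|\nabla u|\to\infty$ at $\partial P$. Then $x=\nabla u$ maps $P$ diffeomorphically onto an open convex set $\Omega$. The Legendre transform $f$ solves (1.1) there, and its derivative is unbounded along any segment ending on $\partial\Omega$ [R, \S26]. Entire solutions of (1.1) are the case $\Omega=\R^n$. Norms of tensors refer to the Hessian metric. Put
$$L=f^{ij}\partial_{x_i}\partial_{x_j}=u^{ij}\partial_{\xi_i}\partial_{\xi_j}+\partial_y=\partial_{\xi_i}(u^{ij}\partial_{\xi_j}),$$
and let $b_p$ be $u$ minus its tangent plane at $p$. For $e\in\R^n$, differentiation of (1.1) gives
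$$Lx_i=0,\quad L(e\cdot\xi)=e_n,\quad Lf=n,\quad Lb_p=n+t-t(p),\quad Lf_{ee}\ge0.\leqno(2.1)$$
Equation (1.2) is preserved by translations, by shears, by adding affine functions of $\mu$, and by the rescalings
$$\tilde u(\mu,y)=\tau^{-1}u(S\mu,\tau y)+\big((n-2)\log\tau-2\log|\det S|\big)y.\leqno(2.2)$$

We shall see that $P=P_\varphi$ and that $t=u_y$ runs through $\R$ on each vertical half line. Since $Lt=0$ and $t\to-\infty$ at $\partial P$, {\it the boundary $\partial P$ may be ignored in the maximum principle} for a subsolution which is bounded above on a bounded region. One adds a small positive multiple of $t$.

We may also use $(\mu,t)$ as coordinates. Put $s=e^t$ and
$$\Phi(\mu,t)=u-ty,\qquad V=D^2_\mu\Phi,\qquad G=V^{-1}=D^2_{x'}f.$$
Thus $\Phi(\cdot,t)$ is the Legendre transform of $f(\cdot,t)$, and $V$ is the Schur complement of $u_{yy}$ in $D^2u$. We have
$$\Phi_{tt}+e^t\det V=0,\qquad L=G^{ij}\partial_{\mu_i}\partial_{\mu_j}+(e^t\det V)^{-1}\partial_t^2,\leqno(2.3)$$
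$$y=-\Phi_t=\varphi(\mu)+\int_0^s\det V\,ds.\leqno(2.4)$$
With $s=|\eta|^2/4$, $\eta\in\R^2$, this says that, as distributions on $\R^{m+2}$,
$$\det V+\Delta_\eta\Phi=-4\pi\varphi(\mu)\,\delta_0(\eta).\leqno(2.5)$$

\section*{\S3. Estimates of the Second Derivatives}

In this section $u$ is a solution on an arbitrary open convex set $P$.

\hd{Lemma 3.1.} {\it Let $\psi\le1$ be smooth on $P$ and let $\ell=e\cdot\xi-a$, $e\neq0$. Suppose that $L\psi\ge-\Lambda$ and $|\ell|\le K$ on $\{\psi>0\}$, where $\Lambda\ge0$. Then on this set}
$$\psi^{4m}f_{ee}\le C(\Lambda K^2+|e_n|K).$$

\noindent{\bf Proof.} Fix $p\in P$. The function $\beta=(x-x(p))\cdot(\xi-p)$ is the sum of $b_p$ and the corresponding function for $f$. So it is nonnegative, it grows at least linearly in $|x|+|\xi|$, and it is proper on $P$. As $L\beta=2n+t-t(p)$, the function $L\log(1+\beta)$ is bounded above. Replacing $\psi$ by $\psi-\eps\log(1+\beta)$ and letting $\eps\to0$ at the end, we may assume $\{\psi>0\}\Subset P$.

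Let $w=f_{ee}=|\nabla\ell|^2$. Write the tensor $T=D^2f_e$ in an orthonormal frame with first vector $e/\sqrt w$. Then $\tr T=e_n$, $Lw=|T|^2$ and $w_i=\sqrt w\,T_{1i}$. Hence
$$L\log w\ge\frac1w\Big(\sum_{i>1}T_{1i}^2+\frac{(\tr T-T_{11})^2}{m}\Big).\leqno(3.1)$$
The right side is at least $|\nabla\log w|^2/2m-e_n^2/w$. At a maximum of $\log w+4m\log\psi+\ell^2/2K^2$ we have $|\nabla\log w|^2\ge8m^2|\nabla\psi|^2/\psi^2-w/K^2$. The terms in $\nabla\psi$ therefore cancel when we apply $L$, and
$$0\ge\frac{w}{2K^2}-\frac{e_n^2}{w}-\frac{4m\Lambda}{\psi}-\frac{|e_n|}{K}.$$
So $\psi w\le C(\Lambda K^2+|e_n|K)$ at that point, and the lemma follows. $\Box$

\hd{Lemma 3.2.} {\it Suppose $\{b_p<h\}\Subset P$. Put $\psi=h-b_p$ and $\vartheta=t-t(p)$. Then $\psi^2u_{yy}\le Ch$ and $\psi|\vartheta|\le Ch$ where $\psi>0$.}

\hd{Proof.} Let $w=u_{yy}$ and $T=D^2u_y$, in an orthonormal frame with first vector $\partial_y/\sqrt w$. By (1.2), $\tr T=-w$ and $Lw=|T|^2$, so (3.1) holds again. Also $\psi_1=-\vartheta/\sqrt w$. Let $N=\max\psi^2w$. At the maximum point $T_{1i}/\sqrt w=-2\psi_i/\psi$, so $T_{11}=2\vartheta/\psi$ and
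$$0\ge\frac{(w+2\vartheta/\psi)^2}{mw}-\frac{2(n+\vartheta)}{\psi}-\frac{2\vartheta^2}{\psi^2w}.$$
Thus $\psi w\le C(1+|\vartheta|)$ there. Starting from any point, move vertically in the direction in which $b_p$ decreases, until $\vartheta=0$. Along the way $\psi$ increases and $d(\vartheta^2/2)=w\,db_p$. Hence $\psi^2\vartheta^2\le2Nh$ at the starting point. So $N\le C(h+\sqrt{Nh})$, and $N\le Ch$. $\Box$

\hd{Proposition 3.3.} {\it We have $P=P_\varphi$ for a convex $\varphi:\R^m\to\R$. Put $d=y-\varphi(\mu)$.

(i) If $\ell=e\cdot\xi-a$ is positive on $P$ and $e_n=1$, then $f_{ee}\le C\ell$. If $P$ contains no line, then $f$ is entire.

(ii) $c\le d\,u_{yy}\le C$.

(iii) The ellipsoid $\{D^2u(p)(\xi-p)\le c\,d(p)\}$ lies in $P$. On it $d\ge d(p)/2$, the Hessian is within a factor $2$ of $D^2u(p)$, and $|D^ku|\le C_kd(p)^{1-k/2}$ for $k\ge3$.

(iv) $D^2u(\mu,y')\le CD^2u(\mu,y)$ for $y'\ge y>\varphi(\mu)$.}

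\hd{Proof.} Let $\ell=e\cdot\xi-a$ be positive on $P$, with $e\ne0$. Lemma 3.1 with $K=2\ell(p)$ and $\psi=1-\ell/K$ gives $f_{ee}\le C|e_n|\ell$ at any point $p$. So $e_n\neq0$. Applying $L$ at a minimum of $\ell+\eps\log(1+\beta)$ shows $e_n\ge0$. Thus $P$ is $\R^n$ or some $P_\varphi$. In the first case Lemma 3.2 with $h\to\infty$ gives $u_{yy}=0$, which is absurd. (This recovers the nonexistence statement of [L-X].)

Take $e_n=1$. Along lines in $\Omega$ with direction $e$, the function $\log\ell$ is $C$-Lipschitz. So these lines never reach $\partial\Omega$. If $P$ contains no line, such vectors $e$ span $\R^n$. This proves (i).

Given $q\in P$, let $\ell$ support $P$ at the boundary point below $q$. Then $\ell\ge d$, with equality at $q$. Since $1=dt(e)^2\le f_{ee}u_{yy}$, the lower bound in (ii) follows. For $p\in P$ and $r>0$, the inequality $u(q)\ge q\cdot x-f(x)$ at $x=x(p)-re$ gives
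$$b_p(q)\ge r\big(\exp(-Cr)\,d(p)-d(q)\big).$$
Take $r=1/C$. Then $d\ge d(p)/6$ on the section $\{b_p<d(p)/6C\}$. This section is bounded, hence compactly contained in $P$. Lemma 3.2 gives the upper bound in (ii), and $|t-t(p)|\le C$ on the section of half the height.

After affine normalization of the smaller section, the equation reads $\det D^2v=\kappa\exp(-a\cdot\nabla v)$ with $|a\cdot\nabla v|\le C$. The usual volume bounds for sections give $c\le\kappa\le C$. The gradient image contains a fixed ball, so $|a|\le C$. Now (F1) and Schauder theory give (iii).

Call a solution {\it normalized} if $\varphi\ge\varphi(0)=0$ and if $u=0$, $D_\mu u=0$, $V=I$ at $o=(0,1)$. For such a solution, (i) with $\ell=y$ gives
$$f_{tt}=u_{yy}^{-1}+u_{yy}^{-2}\,G(D_\mu u_y)\le C\quad\hbox{at }o.$$
With (ii) this yields $cI\le D^2u(o)\le CI$ and $|t(o)|\le C$. By (iii) and convexity, $b_o\ge c|\xi|-C$. By (ii), $u$ and $yt$ are bounded on the segment $\{0\}\times(0,1]$. The inequality $f\ge q\cdot x-u(q)$, for $q$ on this segment, gives $f\ge\max(t,-C)$.

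Hence $\chi=b_o+f$ is bounded on the segment and satisfies $\chi\ge c|\xi|-C$, $\chi\ge t$ and $L\chi\le t+C$. Apply Lemma 3.1 with $\psi=1-(\chi+C)/C'$, where $C'$ is a large constant. It gives $D^2f\le CI$ on the segment. By the symmetries of the equation, this is (iv). $\Box$

\hd{Corollary 3.4.} {\it For normalized solutions and any $R\ge1$, on $\{|\mu|\le R,\ d\le R\}$ we have
$$\varphi+|u|\le C_R,\quad D^2u\ge c_RI,\quad c\log\tfrac1d-C_R\le-t\le C\log\tfrac1d+C_R.\leqno(3.2)$$
Every sequence of normalized solutions has a subsequence for which $\varphi$ converges locally uniformly, and $u$ and $\Phi$ converge smoothly on compact sets, to the corresponding data of a normalized solution.}

\hd{Proof.} By (ii) and (iii), $D^2u$ changes by at most a fixed factor when $d$ doubles along a vertical line. By (iv), the ellipsoid at $(0,\tau)$, $\tau\ge1$, contains a ball of radius $c\sqrt\tau$. Choose $\tau$ large in terms of $R$. Move up the axis, across this ball, and down again, using (ii)--(iv). This gives (3.2), and bounds all derivatives where $d\ge1/R$. The last inequality in (3.2) shows that limits satisfy the boundary condition. $\Box$

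\vskip0.1in
From now on $\varphi\ge\varphi(0)=0$. Let $V_\tau$ be the value of $V$ at $(\mu,y)=(0,\tau)$, and put
$$E_\tau=\{V_\tau(\mu)\le\tau\},\qquad \mathcal R_\tau=\{\mu\in E_\tau,\ 0<d\le\tau\}.$$
The {\it normalization at scale $\tau$} is (2.2) with $S=\sqrt\tau\,V_\tau^{-1/2}$, minus an affine function of $\mu$. It takes $\mathcal R_\tau$ to $\{|\mu|\le1,\ d\le1\}$. For $K\ge1$ it takes $E_{K\tau}$ to a set between the balls of radii $c\sqrt K$ and $C_K$. In particular the sets $\mathcal R_\tau$ exhaust $P$, and $V\ge cV_\tau$ on $\mathcal R_\tau$.

\hd{Lemma 3.5.} {\it For each compact set $Z$ in the $(\mu,t)$-space there are $K,c_Z>0$ with the following property. If $u$ is normalized, and $z\ge0$ and $Lz\le0$ on $\mathcal R_K$, then $\inf_{\mathcal R_1}z\ge c_Z\int_Zz$.}

\hd{Proof.} Choose $h=h(n)$ with $b_o\le h/2$ on $\mathcal R_1$. The set $\{b_o\le h,\ t\ge t(o)-n\}$ is compact in $P$, uniformly in $u$. For large $K$ the interior weak Harnack inequality gives $z\ge a:=2c_Z\int_Zz$ on this set. On the rest of $\{b_o<h\}$ the function $a(1-b_o/h)$ is a subsolution by (2.1). By the maximum principle it lies below $z$. $\Box$

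\section*{\S4. Estimate for $\varphi$ and Proof of Theorem 1.1}

Suppose $M(e)=\sup G(e)$ is finite. Apply Lemma 3.5 to $z=M(e)-G(e)$ at scale $\tau\to\infty$. It shows that $G(e)\to M(e)$ locally uniformly in the normalized coordinates. So $M$ is a limit of quadratic forms on the subspace where it is finite. This proves the last assertion of Theorem 1.1. By duality, {\it $A$ is the greatest form such that $V\ge A$ everywhere}.

The next lemma bounds $\varphi$ linearly by an interior quantity.

\hd{Lemma 4.1.} {\it There is $T=T(n)$ such that the following holds with $Z=\{|\mu|\le4,\ |t|\le T+2\}$. If $u$ is normalized and $V\ge B\ge0$ on $\{|\mu|\le4,\ t\le T+2\}$, with $B$ constant, then}
$$\max_{|\mu|\le1}\varphi\le C\eps,\qquad \eps:=\int_Z\tr(V-B).$$

\noindent{\bf Proof.} We take $T$ so large that $Z$ contains a fixed neighborhood of $o$. The constants below do not depend on $T$. By (3.2) we may assume that $\eps$ is small, and then $I/2\le B\le I$. The function $w=\Phi-\frac12B(\mu)+s\det B$ is convex in $\mu$, and
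$$-w_t=\varphi+\int_0^s(\det V-\det B)\,ds\leqno(4.1)$$
is nonnegative and increasing in $t$. Choose $t_1\in(-T-2,-T-1)$ and $t_2\in(-T,-T+1)$ at which $\int_{|\mu|\le4}\Delta_\mu w\le\eps$. Let $z(\mu)$ be the mean of $-w_t$ over $[t_1,t_2]$, and put $h=\max_{|\mu|\le3}z$. Then $h\le C$, since $z$ is at most the value of $y$ at $t=0$.

By (F2), $z$ is within $C\eps$ of an affine function on $|\mu|\le3$. Since $z\ge0$, it follows that $z\ge5h/12-C\eps$ on $|\mu|\le1/2$. On this ball $\varphi\le h/6$, because $\varphi$ is convex, $\varphi\le z$ and $\varphi(0)=0$. Thus
$$z-\varphi\ge h/4-C\eps\quad\hbox{for }|\mu|\le1/2.$$
On the other hand, for $t\le t_2$ the function $w(\cdot,t)$ is within $C(h+\eps)(1+|t-t_1|)$ of an affine function on $|\mu|\le3$. By (F2) and (4.1),
$$\int_{|\mu|\le1/2}(z-\varphi)\le C(h+\eps)\int_{-\infty}^{t_2}(1+|t-t_1|)^me^tdt\le Ce^{-T}(h+\eps).$$
For large $T$ the two inequalities give $h\le C\eps$. $\Box$

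\hd{Proof of (1.3) and of the necessity of (1.4).} Fix $Z$ as in Lemma 4.1 and a large $K$ as in Lemma 3.5. Among the positive forms $B$ with $V\ge B$ on $\mathcal R_\tau$, let $B_\tau$ have the greatest determinant. Then $cV_\tau\le B_\tau\le V_\tau$. Put $h_\tau=\max_{E_\tau}\varphi$.

Normalize at scale $\tau$, and set $B=B_{K\tau}$ and $Y=\int_Z(B^{-1}-G)$. Lemma 4.1 gives $\tr Y\ge c\,h_\tau/\tau$. Lemma 3.5, applied to each function $(B^{-1}-G)(e)$, gives $G\le B^{-1}-cY$ on $\mathcal R_\tau$. By maximality,
$$\det B_\tau\ge(1+c\,h_\tau/\tau)\det B_{K\tau}.$$
Let $\tau_k=K^k$, $h_k=h_{\tau_k}$ and $v_k=(\det B_{\tau_k})^{1/m}$. Consecutive $v_k$ are comparable, and $h_k\le C\tau_k$. Hence
$$\sum_k\frac{h_kv_k}{\tau_k}\le C\sum_k(v_k-v_{k+1})<\infty.\leqno(4.2)$$
Since $\Sigma_{h_k}\supset E_{\tau_k}$, the integral of $|\Sigma_h|^{-2/m}$ over $[h_k,h_{k+1}]$ is at most $Ch_{k+1}v_k/\tau_k$. Unless $\varphi\equiv0$ we have $h_k\to\infty$. So (4.2) gives (1.3), and Theorem 1.1 is proved.

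Now put
$$\sigma(r)=r^{-2}\max_{|\mu|\le r}\varphi,\qquad D(r)=\int_r^\infty\sigma(\rho)\frac{d\rho}{\rho}.$$
By convexity, (1.4) is equivalent to $D(1)<\infty$. If $A>0$, the $v_k$ are bounded below, and $E_{\tau_k}$ contains a ball of radius comparable to $\sqrt{\tau_k}$. So (4.2) gives $D(1)<\infty$. $\Box$

\section*{\S5. Decay Estimate for $V$}

Let $Q_r=\{|\mu|<r,\ 0<s<r^2\}$, also regarded as a subset of $\R^{m+2}$. A {\it local solution} in $Q_r$ is a smooth function $\Phi$ with $V>0$ which satisfies (2.3) and (2.4). The dilation $r^{-2}\Phi(r\mu,r^2s)$ preserves this class and the values of $V$. If $V\ge B$ in $Q_r$, put
$$\eps(r,B)=\frac1{|Q_r|}\int_{Q_r}(\det V-\det B).$$
In this section $I/2\le B\le2I$. For a positive matrix $a$ we write $\Delta_a=a^{ij}\partial_{\mu_i}\partial_{\mu_j}+\Delta_\eta$.

\hd{Lemma 5.1.} {\it Suppose $V\ge B$ in $Q_1$ and $\bar\eps=\eps(1,B)+\sigma(1)\le1$. For a suitable affine function $\ell(\mu)$, the function $w=\Phi-\frac12B(\mu)+s\det B-\ell$ satisfies
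$$|w|\le C\bar\eps(1+|t|)\ \hbox{ in }Q_{3/4},\qquad \int_{|\mu|<1/2}(\det V-\det B)\,d\mu\le C\bar\eps(1+|t|)^m,\leqno(5.1)$$
$$\Delta_{\cof B}\,w=-4\pi\varphi\,\delta_0-\mathcal N,\qquad \|\mathcal N\|_{L^1(Q_{1/2})}\le C\bar\eps^2.\leqno(5.2)$$}

\noindent{\bf Proof.} We have $\tr(V-B)\le C(\det V-\det B)$. By (F2) we can choose $t_0\in(-1,0)$ and $\ell$ with $|w(\cdot,t_0)|\le C\bar\eps$ on $|\mu|\le7/8$. By (4.1), $w_t(\cdot,t)$ has $L^1$ norm at most $C\bar\eps$ for each $t<0$. Now (F2) gives (5.1). Equation (5.2) is (2.5), with $\mathcal N$ a combination of the minors of $D_\mu^2w$ of order at least two. These are also bounded by (F2). $\Box$

\hd{Lemma 5.2.} {\it Let $\Phi$ be a local solution with $V\ge I/2$ near $\{|\mu-\mu_0|\le\rho,\ s\le2s_0\}$, and let $Y$ be the maximum of $y$ on this set. Let $z$ be either a function with $Lz\ge0$, or a difference $\Phi'-\Phi$ with $\Phi'$ a local solution. Suppose that, for $|\mu-\mu_0|\le\rho$, we have $z\le N$ when $s\le s_0$ and $z\le0$ when $s=s_0$, where $0<N\le c\rho^2$. Then}
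$$z(\mu_0,s)\le CNY/\rho^2\quad\hbox{for }s\le s_0.$$

\noindent{\bf Proof.} Put $\kappa=N/\rho^2$. In the first case compare $z$ with $\kappa(|\mu-\mu_0|^2+4m(Y-y))$. This is a supersolution because $Ly=1$ and $G\le2I$.

In the second case put $\Psi=\Phi(\mu,t+5m\kappa)+\kappa|\mu-\mu_0|^2$. Since $\det(V+2\kappa I)\le e^{4m\kappa}\det V$, we have $\Psi_{tt}+e^t\det D^2_\mu\Psi<0$. So $\Phi'-\Psi+\gamma t$ has no interior maximum, for any $\gamma>0$. The shift in $t$ lowers $\Phi$ by an amount between $0$ and $5m\kappa Y$. Let $\gamma\to0$. $\Box$

\hd{Lemma 5.3.} {\it There are $\theta,\delta\in(0,1)$ such that, if $V\ge B$ in $Q_r$ and $\eps=\eps(r,B)\le\delta$, then there is a form $B'$ with}
$$V\ge B'\ \hbox{in }Q_{\theta r},\qquad|B'-B|\le C\eps,\qquad\eps(\theta r,B')\le\eps/2+C\sigma(r).$$

\noindent{\bf Proof.} Take $r=1$. If $\sigma(1)\ge\delta\eps$, then $B'=B$ will do. It therefore suffices to consider a sequence with $\eps_j\to0$, $\sigma_j(1)/\eps_j\to0$ and $B_j\to B$, and to find $B_j'$ with $\eps(\theta,B_j')\le\eps_j/2$ along a subsequence. The constants below do not depend on $\theta$.

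By (5.1), $w_j\to0$ locally uniformly in $Q_{3/4}$. By (F1), applied to the Legendre transforms in $\mu$, the convergence is smooth. So $w_j/\eps_j$ solves a linear elliptic equation with smoothly converging coefficients. A subsequence converges, smoothly where $s>0$ and in $L^1$, to a function $v$. By (5.2), $\Delta_{\cof B}v=0$ across $\eta=0$ as well. With $S=D^2_\mu v(0)$ we get $|S|\le C$, and $|D^2_\mu v-S|\le C\theta$ in $Q_{2\theta}$. Thus for any fixed $s_1>0$ and large $j$,
$$|V_j-B_j-\eps_jS|\le C_1\theta\eps_j\quad\hbox{in }Q_{2\theta}\cap\{s\ge s_1\}.\leqno(5.3)$$
Take $s_1\le\theta^3$ and put $B_j^*=B_j+\eps_j(S-C_1\theta I)$. For each unit vector $e$, apply Lemma 5.2 to $z=(G_j-(B_j^*)^{-1})(e)$ with $\rho=\theta$ and $s_0=\theta^3$. We may take $N=C\eps_j$ because $G_j\le B_j^{-1}$, and we have $Y\le C\theta^3$. Together with (5.3) this gives
$$V_j\ge B_j':=B_j+\eps_j(S-C\theta I)\quad\hbox{in all of }Q_\theta.$$
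By (5.3) and (5.1),
$$\eps(\theta,B'_j)\le C\theta\eps_j+C\theta^{-m-2}\eps_j\int_0^{s_1}(1+|\log s|)^mds.$$
Choose $\theta$ small, and then $s_1$. $\Box$

\hd{Proposition 5.4.} {\it There is $\delta_0>0$ with the following properties.

(i) If $V\ge I$ in $Q_R$, $r\le R$ and $\eps(R,I)+D(r)\le\delta_0$, then $\eps(r,I)\le C(\eps(R,I)+D(r))$.

(ii) Let $u$ be a solution on $P_\varphi$ with $A=I$. As $r\to\infty$ its dilations converge smoothly on compact sets, modulo affine functions of $\mu$, to $\frac12|\mu|^2-s$. Put $r_k=\theta^{-k}$. For all $k$ with $D(r_k)\le\delta_0/2$ there are forms $B_k\to I$ such that $V\ge B_k$ in $Q_{r_k}$ and, with $\bar\eps_k=\eps(r_k,B_k)+\sigma(r_k)$,}
$$|B_{k+1}-B_k|\le C\bar\eps_{k+1},\qquad\sum_{j\ge k}\bar\eps_j\le CD(r_k).\leqno(5.4)$$

\noindent{\bf Proof.} Iterate Lemma 5.3 downwards from $(R,I)$ to the scale $r$. Since $\rho^2\sigma(\rho)$ is increasing, the values of $\sigma$ which occur add up to at most $CD(r)$. So the values of $\eps$, and the changes in $B$, add up to at most $C(\eps(R,I)+D(r))$. For small $\delta_0$ the hypotheses of the lemma persist. This proves (i).

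For (ii), Corollary 3.4 and the first paragraph of \S4 show that the dilations subconverge to solutions with $V\equiv I$. For such a limit, (2.4) gives $D^2\varphi=-\partial_tV=0$. Hence $\varphi=0$ and the limit is $\frac12|\mu|^2-s$. By (2.4) again, $\eps(R,I)\to0$. Start the iteration at $R=r_N$, and let $N\to\infty$ along a diagonal subsequence. $\Box$

\vskip0.1in
We fix some test functions for later use. Let $\zeta$ be a smooth radial function on $\R^{m+2}$ with small support and integral $1$. Let $a$ range over a compact set of positive matrices. Transform $\zeta$ by the linear change of $\mu$ which turns $\Delta$ into $\Delta_a$, dilate by $r$, and normalize the integral to be $1$. Call the result $\zeta_{a,r}$. Let $\Gamma_a$ be the fundamental solution of $-\Delta_a$. By Newton's theorem,
$$\chi_{a,r}=\Gamma_a*(\zeta_{a,\theta r}-\zeta_{a,r})$$
is smooth and supported in $\bar Q_{r/4}$. Both functions depend smoothly on $a$.

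\section*{\S6. Proof of Main Theorem}

Necessity was proved in \S4. Assume (1.4). By (2.2) we may take $A=I$.

\hd{Existence.} For large $R$ let $\varphi_R(\mu)=\inf_{\mu'}\{\varphi(\mu')+R|\mu-\mu'|^2\}$. This convex function has bounded Hessian, $0\le\varphi_R\le\varphi$, and $\varphi_R\to\varphi$. Put $\tilde\varphi(\mu)=R^{-2}\varphi_R(R\mu)$. Then $\tilde\varphi\le\sigma^*(1+|\mu|^2)$, where $\sigma^*=\sup_{r\ge R}\sigma(r)\to0$. On $\{t<0\}$ define
$$f^0(x',t)=\sup_\mu\{x'\cdot\mu-\tfrac12|\mu|^2+t\tilde\varphi(\mu)\}.$$
This function is convex, and $D^2_{x'}f^0\le I$. Its gradient lies in the graph of $\tilde\varphi$, so its Monge-Amp\`ere measure vanishes. Let $f$ be the supremum of the convex functions $g\le f^0$ with $\det D^2g\ge e^t$ in the Alexandrov sense.

Such functions exist. Let $\varphi^+\ge\tilde\varphi$ be convex with $D^2\varphi^+\le\Lambda I$. Define a bounded function $\kappa(t)\ge0$ by
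$$\kappa''=-e^t(1+\Lambda|t|)^m,\qquad\kappa'(-\infty)=\kappa(0)=0.$$
The Legendre transform in $\mu$ of $\frac12|\mu|^2-t\varphi^++\kappa(t)$ is then admissible. By Perron's argument, $f$ is an Alexandrov solution of (1.1). By concavity of $\det^{1/n}$, the function
$$\tfrac12\big(f(x'+a,t)+f(x'-a,t)-|a|^2\big)$$
is admissible for every $a$. Therefore $D^2_{x'}f\le I$.

Next, $f$ is strictly convex, and hence smooth. A contact set contains no line. So by (F1) a nontrivial one reaches $t=0$ and contains a non-horizontal segment. On a tube of radius $\sqrt h$ about this segment, $f$ exceeds its supporting plane by at most $h$. The tube has volume of order $h^{m/2}$. This contradicts the volume bound $O(h^{n/2})$ which follows from the local lower bound on $\det D^2f$.

Let $\Phi$ be the Legendre transform of $f$ in $x'$. Then $V\ge I$ and
$$\tfrac12|\mu|^2-t\tilde\varphi\le\Phi\le\tfrac12|\mu|^2-t\varphi^++\kappa(t).$$
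The choice $\varphi^+=\tilde\varphi$ shows that $-\Phi_t\to\tilde\varphi$ as $t\to-\infty$, so $\Phi$ is a local solution. The function $w=\Phi-\frac12|\mu|^2+s-1$ tends to $0$ as $t\to0$. The choice $\varphi^+=\sigma^*(1+|\mu|^2)$ gives $w\le C\sigma^*$ for $|\mu|\le1$, $s=1/4$. Since $-w_t$ is nonnegative and increasing, it is at most $C\sigma^*$ there. By (4.1), $\eps(1/2,I)\le C\sigma^*$.

Undo the dilation. We obtain local solutions $\Phi_R$ in $Q_R$ with boundary function $\varphi_R$ and $V\ge I$. By Proposition 5.4(i),
$$\eps(r,I)\le C(\sigma^*+D(r))\quad\hbox{for }r_*\le r\le R/2,\leqno(6.1)$$
where $r_*$ is independent of $R$. By (5.1) the $\Phi_R$ are locally bounded modulo affine functions of $\mu$. They are uniformly convex in $\mu$. So their Legendre transforms subconverge to an entire solution of (1.1), smoothly by (F1). By (2.4) and (5.1),
$$\int_{|\mu|<r/2}(y-\varphi_R)\,d\mu\le C_r\,s(1+|t|)^m$$
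for small $s$, uniformly in $R$. Hence the limit has gradient image $P_\varphi$. It satisfies $V\ge I$ and $\eps(r,I)\le CD(r)\to0$, so its form at infinity is $I$.

\hd{Uniqueness.} Let $\Phi$ and $\Phi'$ belong to two solutions on $P_\varphi$ with $A=I$. Put $v=\Phi'-\Phi$ and
$$N_k=r_k^{-2}\inf_{\ell}\sup_{Q_{r_k}}|v-\ell(\mu)|,$$
with $\ell$ affine. We have $v_t=d-d'$. By (3.2), after dilation $d$ and $d'$ decay exponentially as $t\to-\infty$, uniformly in $k$. So Proposition 5.4(ii) gives $N_k\to0$.

The singular terms in (2.5) cancel, and cofactor matrices of Hessians are divergence free. Thus, for every affine $\ell$,
$$\Delta_\eta v+\partial_{\mu_i}\partial_{\mu_j}\big(a^{ij}(v-\ell)\big)=0\ \hbox{ on }\R^{m+2},\qquad a=\int_0^1\cof\big(V+\lambda(V'-V)\big)d\lambda.\leqno(6.2)$$
Let $a_k$ be the same integral formed from $B_k$ and $B_k'$. Put $\gamma_k=\bar\eps_k+\bar\eps_k'$, so that $\sum\gamma_k<\infty$. Convex combinations of the functions $w,w'$ of Lemma 5.1 are convex in $\mu$. So (5.1) and (F2) show that $|a-a_k|$ has mean at most $C\gamma_k$ over $Q_{r_k/2}$. Also $|a_k-a_{k-1}|\le C\gamma_k$.

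Put $S_k=\int\zeta_{a_k,r_k}D^2_\mu v$. Then $|S_k|\le CN_k\to0$. Replacing $a_{k-1}$ by $a_k$ in $S_{k-1}$ changes it by at most $C\gamma_kN_k$. Testing (6.2) against $D^2_\mu\chi_{a_k,r_k}$ then gives $|S_{k-1}-S_k|\le C\gamma_kN_k$. Hence
$$|S_k|\le C\sum_{j>k}\gamma_jN_j.\leqno(6.3)$$

We claim that for some fixed $l\ge1$ and all large $k$,
$$N_{k-l}\le C|S_k|+\tfrac12N_k.\leqno(6.4)$$
We may assume $N_k>0$. Dilate $Q_{r_k}$ to $Q_1$, subtract the best $\ell$ from $v$, and divide by $N_k$. Any sequence of these functions subconverges, smoothly where $s>0$, to a harmonic function $v_\infty$ with $|v_\infty|\le1$. It extends harmonically across $\eta=0$.

The convergence is uniform on $Q_{1/2}$. Indeed, by Lemma 5.2 applied to $v$ and to $-v$, the values at $(\mu_0,s)$, $s\le s_0$, lie within $C(s_0+o(1))/\rho^2$ of the range of values on $\{|\mu-\mu_0|\le\rho,\ s=s_0\}$. We choose $\rho$ small and then $s_0$.

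By the mean value property, $S_k/N_k\to S=D^2_\mu v_\infty(0)$. Since $v_\infty$ is harmonic and radial in $\eta$,
$$v_\infty=\ell(\mu)+\tfrac12S(\mu)-s\tr S+O(r^3)\quad\hbox{in }Q_r.$$
Taking $r=\theta^l$ small proves (6.4).

By (6.3) and (6.4), $N_{k-l}\le\frac34\sup_{j\ge k}N_j$ for all large $k$. Taking suprema shows that $N_k=0$ for large $k$. So $v$ is an affine function of $\mu$. The two functions $f$ therefore differ by a translation in $x'$ and a constant. $\Box$

\vskip0.1in
We denote this solution, modulo affine functions of $\mu$, by $u[\varphi,A]$. It depends continuously on $A$, by uniqueness and the compactness argument following (6.1).

\section*{\S7. Proof of Theorem 1.2 and Corollary 1.3}

Invariant K\"ahler metrics on $X_\varphi$ correspond to symplectic potentials $u$ on $P=P_\varphi$ modulo affine functions; see [A-C, \S2] for this theory of Guillemin and Abreu. We scale $u$ so that $u-\ell\log\ell$ is smooth near an interior point of a facet $\{\ell=0\}$. The metric is Ricci flat if and only if $\log\det D^2u+a\cdot\nabla u$ is constant for some vector $a$. Comparing logarithms at the facets gives $a=(0,\dots,0,1)$. So, after adding a multiple of $y$, the potential is a solution on $P$. We prove the converse.

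\hd{Lemma 7.1.} {\it If $\varphi$ is Delzant, every solution on $P_\varphi$ defines a smooth K\"ahler metric on $X_\varphi$.}

\hd{Proof.} Here constants may depend on $u$ and on the point considered. By Proposition 3.3(i), $f$ is entire. Let $X$ be the complex toric manifold with one chart $\mathbb C^n$ for each vertex. Move a vertex to $0$, and use its normals as a basis. Then $P$ lies in the positive orthant, $x_j=\log|z_j|^2$ and $t=\sum x_j$.

The function $F(z)=f(x)$ increases in each $|z_j|$. It is bounded below because $u$ is bounded near $0$. So it extends to a locally bounded plurisubharmonic solution of $\det F_{j\bar k}=1$ on $\mathbb C^n$. Where $z$ is bounded, $\xi$ is bounded by convexity. There $|z_j|^2\ge ce^t$, and (3.2) gives $F_{j\bar j}=f_{jj}/|z_j|^2\le Ce^{-t}$.

Fix $\xi^0\in\partial P$ and use a vertex of the smallest face containing it. Near $\xi^0$, short segments in the positive coordinate directions stay in $P$, and $u$ is bounded. So $z$ is bounded over a ball $\{|\xi-\xi^0|<2r_0\}$. For $a\in\mathbb C^n$ with $0<|a|\le1$ put
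$$v(z)=\frac{1}{2\pi|a|^2}\int_0^{2\pi}\big(F(z+e^{i\alpha}a)-F(z)\big)d\alpha\ge0.$$
Over this ball $v$ is bounded. Distinguishing the cases $|a|^2\le ce^t$ and $|a|^2>ce^t$, we also get $v\le Ce^{-t}$ uniformly in $a$. By the arithmetic-geometric mean inequality, $F^{j\bar k}v_{j\bar k}\ge0$ on the open orbit. This operator agrees with $L$ on invariant functions.

Let $N(r)$ be the supremum of $v$ over $P\cap\{|\xi-\xi^0|<r\}$. Take $p$ in this set and $0<\rho\le 2r_0-r$. Let $p'$ be obtained from $p$ by increasing $y$ by $\delta\ll\rho$. By (3.2) and Proposition 3.3(ii),
$$b_{p'}\ge c\rho^2\ \hbox{ for }|\xi-p|=\rho,\qquad b_{p'}(p)\le C\delta,\qquad e^{-t(p')}\le C\delta^{-C}.$$
Apply the maximum principle to $v-CN(r+\rho)\rho^{-2}b_{p'}$ on $\{|\xi-p|<\rho,\ t<t(p')-n\}$, where $Lb_{p'}<0$. With $\delta$ a small multiple of $\rho^2$ we get
$$N(r)\le\tfrac12N(r+\rho)+C\rho^{-C}.$$
The standard iteration of this inequality gives $N(r_0)\le C$, independently of $a$. Letting $a\to0$ bounds $F_{j\bar k}$ over a neighborhood of $\xi^0$.

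Thus any sequence in the open orbit with $\xi$ bounded has a subsequence along which $z$ and $F_{j\bar k}$ are bounded in one chart. It follows that the K\"ahler form is locally bounded on $X$. A plurisubharmonic solution of $\det F_{j\bar k}=1$ with bounded Laplacian is $C^{2,\alpha}$ by [W], and hence smooth. The same subsequence statement shows that the moment map is proper, with image $\bar P$. By the classification in [K-L], the resulting toric symplectic manifold is $X_\varphi$. $\Box$

\hd{Proof of Theorem 1.2.} Put a vertex at $0$ and let $\ell$ be the average of the defining functions of the facets through it. Then $\sqrt\ell$ is proper, and it is Lipschitz by Proposition 3.3(i). So the metric is complete.

Up to constant factors, the volume of an invariant set is the Lebesgue measure of its image. Likewise the distance to the fixed point is the Hessian distance to $0$. By Proposition 3.3(ii) and Corollary 3.4, the preimage of $\mathcal R_\tau$ lies, up to a null set, between the balls of radii $c\sqrt\tau$ and $C\sqrt\tau$. Therefore $\operatorname{Vol}B(\sqrt\tau)$ is comparable to
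$$\tau^{(n+1)/2}(\det V_\tau)^{-1/2}.$$
For $\tau\ge1$ we have $V_\tau\le CV_1$, and $V\ge cV_\tau$ on $\mathcal R_\tau$. This gives the lower bound. It also shows that the growth is $O(r^{n+1})$ exactly when $A>0$. Now apply the Main Theorem. $\Box$

\hd{Proof of Corollary 1.3.} For $q>1$ put $\nu_0=0$ and
$$c(\nu)=\sum_{0\le i<j\le m}|\nu_i-\nu_j|^q,\qquad\varphi(\mu)=\max_{\nu\in\mathbb Z^m}\{\nu\cdot\mu-c(\nu)\}.$$
These heights induce the unimodular triangulation of $\R^m$ by the hyperplanes $\nu_i-\nu_j\in\mathbb Z$. So $\varphi$ is Delzant, and all facets are compact. It grows like $|\mu|^{q/(q-1)}$. By Theorems 1.1 and 1.2, $X_\varphi$ carries an invariant Ricci flat metric if and only if $q>2$. Fix such a $q$.

A generic proper component of the moment map is a Morse function with infinitely many critical points, all of even index. So $X_\varphi$ is simply connected and has infinite dimensional homology.

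Suppose it were a nontrivial K\"ahler product. A compact factor would have no holomorphic vector fields, which is incompatible with an open orbit. If both factors were noncompact, every compact subvariety would have codimension at least two. But $X_\varphi$ contains compact toric divisors. So the metric is irreducible, and by Berger's list its holonomy is $SU(n)$ or $Sp(n/2)$. For $n\ge3$ a holomorphic symplectic form restricts to a nonzero $2$-form on any divisor. A compact toric manifold has no such holomorphic form, so the holonomy is $SU(n)$. $\Box$

\section*{\S8. Proof of Theorem 1.4}

We first show that the linear Gibbons-Hawking formula holds up to a quadratic error. The estimates in this section are uniform for $A$ in a compact set of positive forms.

\hd{Lemma 8.1.} {\it For $u[\varphi,I]$ and $r=r_k$ with $D(r)\le\delta_0/2$,}
$$\int\zeta_{I,r}V=I+4\pi\int_{\R^m}\varphi(\mu)\,D^2_\mu(\Gamma_I*\zeta_{I,r})(\mu,0)\,d\mu+O(D(r)^2).$$

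\noindent{\bf Proof.} Put $a_j=\cof B_j$ and $\bar V_j=\int\zeta_{a_j,r_j}V$, so that $\bar V_j\to I$. The mean of $|V-B_j|$ over $Q_{r_j}$ is $O(\bar\eps_j)$. So replacing $a_{j-1}$ by $a_j$ in $\bar V_{j-1}$ costs $O(\bar\eps_j^2)$. Testing (5.2) against $D^2_\mu\chi_{a_j,r_j}$ gives
$$\bar V_{j-1}-\bar V_j=4\pi\int\varphi\,D^2_\mu\chi_{a_j,r_j}(\mu,0)\,d\mu+O(\bar\eps_j^2).$$
Replacing $a_j$ by $I$ here costs $O(D(r)\sigma(r_j))$, and replacing $a_k$ by $I$ in $\bar V_k$ costs $O(D(r)^2)$. Sum over $j>k$ and use (5.4). $\Box$

\vskip0.1in
Now let $n=3$. For $a,b>0$ put $\psi=(a|\mu_1|+b|\mu_2|-1)_+$ and
$$\mathcal K_\psi(A)=\frac{\sqrt{\det A}}{\pi}\int_{\R^2}\frac{D^2\psi}{A(\mu)}\,d\mu.$$
This is the Newton potential of $D^2\psi$ at the origin, in coordinates where $A=I$. It is smooth in $A$. We have $\psi_{11}=a^2\delta(a|\mu_1|+b|\mu_2|-1)+2a\,\delta(\mu_1)1_{\{b|\mu_2|>1\}}$, and similarly for $\psi_{22}$. So for $A=\operatorname{diag}(p^2,q^2)$,
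$$\mathcal K_\psi(A)=2\operatorname{diag}\Big(a^2+\kappa ab\frac pq,\ b^2+\kappa ab\frac qp\Big),\qquad\kappa=\frac2\pi.\leqno(8.1)$$

Call a Delzant function {\it finite} if it vanishes near $0$ and its slopes are all the lattice points of a convex lattice polygon. An example is $\max(0,\mu_1-1,\mu_2-1)$.

\hd{Lemma 8.2.} {\it Let $\varphi$ be a finite Delzant function and let $\lambda>0$ be small. There are finite Delzant functions $\varphi_R$, $R\to\infty$, equal to $\varphi$ on balls whose radii tend to infinity, with the following property. If $A_R\to A>0$, then every sequence of the solutions $u[\varphi_R,A_R]$ subconverges to some $u[\varphi,A']$ with
$$A'=A+\lambda\mathcal K_\psi(A)+O(\lambda^2).$$
The bound on $\lambda$ and the error term are independent of $\varphi$, and locally uniform in $a,b,A$.}

\hd{Proof.} Let $c(\nu)$ be the Legendre transform of $\varphi+\lambda R^2\psi(\mu/R)$, evaluated at the lattice points where it is finite. For large $R$ it has the old values at the old slopes. At the new points it is at least $c_1R|\nu|$, where $c_1>0$ depends on $\varphi$ and $\psi$.

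Lower the new values one at a time, each by a positive amount less than $1$ and sufficiently small in terms of the preceding steps. Each step makes that point a vertex of the induced subdivision, and cuts the cells containing it into triangles. The result is a triangulation using all the lattice points. In the plane such a triangulation is unimodular. So $\varphi_R=\max(\nu\cdot\mu-c(\nu))$ is a finite Delzant function. It equals $\varphi$ for $|\mu|\le c_1R/2$. Moreover
$$0\le\varphi_R\le\varphi+\lambda R^2\psi(\mu/R)+1,\qquad R^{-2}\varphi_R(R\mu)\to\lambda\psi(\mu),$$
the limit holding because the lattice $R^{-1}\mathbb Z^2$ becomes dense.

In particular $D_{\varphi_R}(r)\le D_\varphi(r)+C\lambda+r^{-2}$. Proposition 5.4 and the argument after (6.1) give a subsequential limit on $P_\varphi$ with $V\ge A$. It equals $u[\varphi,A']$ for some $A'\ge A$. In Lemma 8.1, applied in coordinates where $A_R=I$, let $R\to\infty$ and then $r\to\infty$. The left side tends to $A'$. The part of the integral where $\varphi_R=\varphi$ is $O(D_\varphi(r))$ and tends to $0$. After dilation by $R$, dominated convergence and integration by parts show that the rest tends to $\lambda\mathcal K_\psi(A)$. $\Box$

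\vskip0.1in
So a distant change of the polyhedron can imitate a change of the form at infinity. Going outwards, the form follows $\dot A=-\mathcal K_\psi(A)$. By (8.1) this reads
$$\dot p=-\frac{a^2}p-\kappa\frac{ab}q,\qquad\dot q=-\frac{b^2}q-\kappa\frac{ab}p.\leqno(8.2)$$

\hd{Lemma 8.3.} {\it Let $0<p_0<p_1$ and $0<q_1<q_0$. There is a common choice of positive piecewise continuous functions $a,b$, on a finite time interval, which drives both $(p_0,q_0)$ and $(p_1,q_1)$ by (8.2) as close to $(0,0)$ as we please and preserves these inequalities.}

\hd{Proof.} All four quantities decrease. Take $a=\gamma p_0$ and $b=q_1$, with $\gamma>0$ small. For $\alpha=p_0/p_1$ and $\beta=q_1/q_0$ we find $(\log q_1)^{\cdot}\le-1$ and
$$(\log\alpha)^{\cdot}=\kappa\gamma(\alpha-\beta)-\gamma^2(1-\alpha^2),\qquad(\log\beta)^{\cdot}=-(1-\beta^2)-\kappa\gamma(\alpha-\beta).$$
While $\alpha,\beta<1$, the logarithms of all four quantities have bounded derivatives. For small $\gamma$, $\beta$ decays exponentially at a rate independent of $\gamma$. Hence $\alpha$ reaches $(1+\alpha(0))/2$ at a finite time, which tends to infinity as $\gamma\to0$. Stop there. Then $q_1$ is as small as we please, and $p_0<p_1<2p_0$.

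Repeat this with the indices $0,1$ and the letters $p,q$ interchanged. Now $p_0$ is as small as we please, and $q_1<q_0<2q_1$. Repeating the first step once more makes $p_1$ small too. $\Box$

\hd{Proof of Theorem 1.4.} Let $\varphi$ be a finite Delzant function. Let $A_i=\operatorname{diag}(p_i^2,q_i^2)$, $i=0,1$, be as in Lemma 8.3, and let $A_i^*$ be the small forms reached at the end. Divide the time interval into $N$ steps of length $\lambda$. Apply the construction of Lemma 8.2 once for each step, with the corresponding $a,b$ and with scales $R_1\ll\dots\ll R_N$. Call the resulting function $\varphi^*$.

Let $R_N,\dots,R_1$ tend to infinity in this order, along subsequences. Then $u[\varphi^*,A_i^*]$ tends to some $u[\varphi,\hat A_i]$. The form $\hat A_i$ arises from $A_i^*$ by Euler's scheme for the time-reversed equation $\dot A=\mathcal K_\psi(A)$, with errors $O(\lambda^2)$ per step. So $\hat A_i\to A_i$ as $N\to\infty$. Recall that $u[\varphi,A]$ is continuous in $A$. We can therefore choose $\varphi^*$ equal to $\varphi$ on any given ball, with both $u[\varphi^*,A_i^*]$ as close as we please to $u[\varphi,A_i]$ on any given compact set.

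Start with $A_0=\operatorname{diag}(1,4)$ and $A_1=\operatorname{diag}(4,1)$, and repeat this procedure. We obtain functions $\varphi^k$, which stabilize on every ball to a Delzant function $\varphi$, and forms $A_i^k\to0$. At the first stage choose a point where the Hessians of the two solutions differ. At stage $k$ choose, for each $i$, a point where $|V|<2|A_i^k|$. Take all later errors so small that the solutions converge and these conditions hold in the limit.

By Corollary 3.4 the two limits are solutions on $P_\varphi$. They are entire by Proposition 3.3(i), and their Hessians differ. Each satisfies $\inf|V|=0$. Since $V\ge A\ge0$, both have $A=0$. $\Box$

\end{document}
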